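\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Bergman densities and sharp curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we bound the Bergman density of an arbitrary Hermitian holomorphic vector bundle over a Riemann surface by its curvature, with the optimal constant. On the plane, the $L^2$ norm of the density is at most that of the positive part of the curvature. On a compact surface the same holds after a shift of the curvature which does not depend on the bundle, and on the round sphere we find the optimal shift and all cases of equality. As applications, we determine the optimal coefficient of the field term in the Lieb--Thirring inequality for the two-dimensional Pauli operator with a magnetic field of finite energy, and we show that the determinant of the Dolbeault Laplacian increases along the Yang--Mills flow on the sphere.
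\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Throughout this paper, $X$ is a Riemann surface with a smooth area form $\omega$, and $(E,h)$ is a holomorphic vector bundle over $X$ with a smooth Hermitian metric. We compare two Hermitian endomorphisms of $E$. The first is the mean curvature $\Lambda$ of the Chern connection and the second is the Bergman density $\rho$. They are given by
\begin{align}\label{defs}
\frac{\sqrt{-1}}{2\pi}\Theta=\Lambda\,\omega,\qquad \rho=\sum_j\langle\,\cdot\,,u_j\rangle u_j,
\end{align}
where $\{u_j\}$ is an orthonormal basis of the space of $L^2$ holomorphic sections. For a Hermitian endomorphism $S$, we write $S_\pm\geq0$ for its positive and negative parts, and $\|S\|^2=\int_X\tr S^2\,\omega$. On $\C$ and on $\PP^1$ we always take
\begin{align}\label{omega}
\omega=g^2\,\frac{dm}{\pi},\qquad g=\frac{1}{1+\kappa|z|^2},
\end{align}
where $dm$ is Lebesgue measure, $\kappa=0$ for $\C$ and $\kappa=1$ for $\PP^1$.

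For high powers of a line bundle, $\rho$ is asymptotically bounded by $\Lambda_+$, with asymptotic equality in the positive case (cf. \cite{Tian}, \cite{E1}, \cite{B1}). For a fixed metric there is no such pointwise bound, since $\rho$ can be positive where $\Lambda$ vanishes. For line bundles over $\C$, two sharp global substitutes are classical. The Aharonov--Casher theorem \cite{AC} gives $\int\rho\,\omega\leq\int\Lambda_+\omega$ when the curvature has compact support, and the mean value inequality gives $\sup\rho\leq\sup\Lambda_+$.

In this setting $\rho/\pi$ is the density of zero modes of the Pauli operator with magnetic field $B=2\Lambda$. Controlling this density by a non-constant field is a central difficulty in the theory of magnetic Lieb--Thirring inequalities (see \cite{E2}, \cite{Sob}, \cite[\S1.3]{ES}, \cite{FK}). The norm which matters for stability of matter is the $L^2$ norm of $B$, whose square is the field energy \cite{LLS}. One is thus led to the following question on optimal constants.

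\medskip
\noindent{\bf Problem:} \textsl{What is the least $c$ such that $\|\rho\|\leq c\|\Lambda_+\|$ for all Hermitian line bundles over $\C$? What is the best coefficient of $\|B\|_2\|V\|_2$ in a Lieb--Thirring inequality for the Pauli operator with electric potential $-V$?}
\medskip

As far as we know, the only available upper bounds for $c$ come from the inequality
\begin{align}\label{LT}
\int_{\R^2}\Big(\sum_j|\psi_j|^2\Big)^2dm\leq\frac{\mathsf r}{2\pi}\sum_j\int_{\R^2}|(\nabla-\sqrt{-1}A)\psi_j|^2dm
\end{align}
for orthonormal functions, which gives $c\leq\mathsf r$. One may take $\mathsf r=1.456$ by \cite{FHJN}. The recent sharp one-dimensional inequality for matrix potentials \cite{OAI}, combined with the lifting argument of \cite{LW}, gives $\mathsf r=2/\sqrt3$. This route cannot reach the semiclassical value $1$, because a single function with $A=0$ already forces $\mathsf r>1.07$ (cf. \cite{Wein}). We will show that nevertheless $c=1$, in every rank, and that the best coefficient is $1/2\pi$.

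In Section 1, we apply a complex form of H\'elein's calibration for the isoperimetric inequality \cite{Hel} to the squared norm of the Bergman kernel. The outcome is a local estimate.

\begin{thm}\label{A}
Let $X$ be an open subset of $\C$ or of $\PP^1$. For every $(E,h)$ over $X$ and every real $\eta\in C_c^\infty(X)$,
\begin{align}\label{local}
\int_X\eta^2\tr\rho^2\,\omega\leq\int_X\eta^2\tr\big(\rho(\Lambda+\kappa)\big)\,\omega+\int_X|\db\eta|^2\tr\rho\,\omega,
\end{align}
where $|\db\eta|=g^{-1}|\p\eta/\p\bar z|$.
\end{thm}

In Section 2, we derive the global inequalities. No sign or growth condition is imposed on the curvature.

\begin{thm}\label{B}
Every $(E,h)$ over $\C$ satisfies $\|\rho\|\leq\|\Lambda_+\|$. The constant $1$ is optimal, already for line bundles.
\end{thm}

\begin{thm}\label{C}
For a compact Riemann surface $(X,\omega)$ there is a constant $C$ such that every $(E,h)$ over $X$, of any rank, satisfies $\|\rho\|\leq\|(\Lambda+C)_+\|$.

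On $\PP^1$ one can take $C=1$. Equality then holds if and only if $(E,h)$ is a holomorphic orthogonal direct sum of a bundle with $\Lambda\leq-1$ and of line bundles $\mathcal O(k)$, $k\geq0$, with their Fubini--Study metrics. Either part may be absent.
\end{thm}

Section 3 contains two applications. The first one passes from zero modes to arbitrary states. For a smooth vector potential $A$ on $\R^2$ with $B=\operatorname{curl}A$, let
$$P_A=H_+\oplus H_-,\qquad H_\pm=-(\nabla-\sqrt{-1}A)^2\mp B,$$
be the Pauli operator, defined by its quadratic form on $C_c^\infty(\R^2,\C^2)$. We write $\|\cdot\|_2$ for the norm of $L^2(dm)$.

\begin{thm}\label{D}
For every $\ve>0$ there is a constant $C_\ve$ with the following property. If $B\in L^2$ and $0\leq V\in L^2$, then the negative eigenvalues $e_j$ of $P_A-V$ satisfy
\begin{align}\label{pauli}
\sum_j|e_j|\leq\frac{1+\ve}{2\pi}\|B\|_2\|V\|_2+C_\ve\|V\|_2^2.
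\end{align}
No such inequality holds with a coefficient smaller than $1/2\pi$.
\end{thm}

Inequalities of this shape go back to Lieb, Loss and Solovej \cite{LLS}, in dimension three. The value $1/2\pi$ is the coefficient of the lowest Landau level in the semiclassical theory of constant fields \cite{LSY}. We do not know whether one can take $\ve=0$ in (\ref{pauli}), nor whether Theorem \ref{B} holds in $L^p$ with constant $1$ for $p\neq1,2,\infty$.

The second application concerns the zeta-regularized determinant $\det'\Delta_h$ of $\Delta_h=\db^*\db$ on sections of $E$. For line bundles over $\PP^1$, Berman \cite{B2} proved that it is largest at the Fubini--Study metric. We obtain a monotonicity theorem in every rank.

\begin{thm}\label{E}
Let $E$ be a holomorphic vector bundle of slope $\mu$ over $\PP^1$, and let $h_t$ solve Donaldson's flow $h^{-1}\dot h=-(\Lambda-\mu)$. Then $\frac{d}{dt}\log\det'\Delta_{h_t}\geq0$. Equality holds at time $t$ if and only if $(E,h_t)$ is a holomorphic orthogonal direct sum of line bundles with Fubini--Study metrics.
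\end{thm}

\section{Bergman densities and a local inequality}

In this section $M$ denotes $\C$ or $\PP^1$, with the form (\ref{omega}). We begin with an integral identity on $M\times M$, and then use it to estimate the density of a finite family of sections.

\subsection{A calibration identity}
For distinct points $x,y\in\C$, put
$$\chi(x,y)=\frac{x-y}{\bar x-\bar y},\qquad\text{so that }|\chi|=1.$$
The symbols $\p_x$, $\p_y$ denote the holomorphic derivatives in the complex variables $x$, $y$. Double integrals without an indicated measure are taken with respect to $\omega(x)\omega(y)$. The following lemma is a version of the calibration of \cite{Hel}.

\begin{lemma}\label{calib}
For every $k\in C_c^\infty(M\times M)$,
\begin{align}\label{cal}
\int_Mk(x,x)\,\omega-\kappa\iint k=-\iint\chi\,\frac{\p_x\p_yk}{g(x)g(y)}.
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $k$ has compact support in $\C\times\C$, and set $\psi=\chi g(x)g(y)$. For fixed $y$, the function $\psi$ is bounded, smooth for $x\neq y$, and has locally integrable gradient. Its distributional derivative is therefore the pointwise one,
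$$\p_x\psi=\frac{g(x)^2q(y)}{\bar x-\bar y},\qquad q(y)=(1+\kappa\bar xy)g(y).$$
Now fix $x$. We have $q(x)=1$, $\p_yq=\kappa(\bar x-\bar y)g(y)^2$ and $\p_y(\bar x-\bar y)^{-1}=-\pi\delta_x$. Hence
$$\p_y\p_x\psi=\kappa\,g(x)^2g(y)^2-\pi g(x)^2\delta_x.$$
Two integrations by parts give
$$\iint\psi\,\p_x\p_yk\;dm\,dm=\kappa\iint g(x)^2g(y)^2k\;dm\,dm-\pi\int g(x)^2k(x,x)\,dm.$$
Dividing by $-\pi^2$, we obtain (\ref{cal}).

For a general $k$ on $\PP^1\times\PP^1$, choose $\zeta\in C_c^\infty(\C)$ equal to $1$ near $0$, and apply the first case to $\zeta_r(x)\zeta_r(y)k$, where $\zeta_r(z)=\zeta(z/r)$. The functions $k$, $\p_xk/g(x)$, $\p_yk/g(y)$ and $\p_x\p_yk/(g(x)g(y))$ are bounded, and $\int g^{-1}|\p_z\zeta_r|\,\omega=O(1/r)$. So we may let $r\to\infty$.
\end{proof}

\subsection{The local inequality}
Let $X\subset M$ be open. Denote by $D$ and $\bar D$ the covariant derivatives of the Chern connection along $\p/\p z$ and $\p/\p\bar z$. For a smooth section $u$, set
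$$\|u\|^2=\int_X|u|^2\omega,\qquad\|\nabla'u\|=\|g^{-1}Du\|,\qquad\|\db u\|=\|g^{-1}\bar Du\|.$$
Since $[D,\bar D]=g^2\Lambda$, every compactly supported section satisfies the Bochner--Kodaira identity
\begin{align}\label{BK}
\|\nabla'u\|^2=\|\db u\|^2+\int_X\langle\Lambda u,u\rangle\,\omega.
\end{align}
By the density of a finite family $u_1,\dots,u_N$ we mean $\rho=\sum_j\langle\,\cdot\,,u_j\rangle u_j$.

\begin{prop}\label{main}
Let $u_1,\dots,u_N$ be smooth sections over $X$ with density $\rho$. Assume that, for some $\lambda\geq0$ and all $c\in\C^N$,
\begin{align}\label{hyp}
\Big\|\sum_jc_ju_j\Big\|^2\leq|c|^2,\qquad\Big\|\sum_jc_j\db u_j\Big\|^2\leq\lambda|c|^2.
\end{align}
Let $\eta\in C_c^\infty(X)$ be real with $|\eta|\leq1$, and put
$$a^2=\sum_j\|\nabla'(\eta u_j)\|^2,\qquad\nu=\int_{\supp\eta}\tr\rho\,\omega.$$
Then
\begin{align}\label{mainineq}
\int_X\eta^2\tr\rho^2\,\omega\leq\kappa\int_X\eta^2\tr\rho\,\omega+\big(a+\sqrt{\lambda\nu}\big)^2.
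\end{align}
\end{prop}

\begin{proof}
For two $N$-tuples $s,t$ of $L^2$ sections, let $G_s$ be the Gram matrix of $s$, and define
$$K_{s,t}(x,y)=\sum_js_j(x)\otimes\overline{t_j(y)}\in E_x\otimes\overline{E_y}.$$
Then
\begin{align}\label{K}
\langle K_{s,t},K_{s',t'}\rangle=\sum_{i,j}\langle s_i,s'_j\rangle(x)\,\langle t'_j,t_i\rangle(y),\qquad\iint|K_{s,t}|^2=\tr(G_sG_t).
\end{align}
The function $k_0=|K_{u,u}|^2$ is smooth, symmetric and nonnegative, and $k_0(x,x)=\tr\rho(x)^2$. Since $G_u\leq I$, we also have $\int_Xk_0(x,y)\,\omega(y)\leq\tr\rho(x)$. We apply Lemma \ref{calib} to $k=\eta(x)\eta(y)k_0$. From $2\eta(x)\eta(y)\leq\eta(x)^2+\eta(y)^2$ we get
\begin{align}\label{mass}
\iint k\leq\int_X\eta^2\tr\rho\,\omega.
\end{align}

It remains to estimate the right hand side of (\ref{cal}). Put
$$w_j=g^{-1}D(\eta u_j),\qquad v_j=g^{-1}\eta\,\bar Du_j,\qquad s_j=\mathbf 1_{\supp\eta}\,u_j.$$
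The connection is metric, so
$$g^{-1}\p_z\big(\eta\langle u_i,u_j\rangle\big)=\langle w_i,s_j\rangle+\langle s_i,v_j\rangle.$$
Using this in both variables, together with the first formula in (\ref{K}), we find
\begin{align}\label{four}
\frac{\p_x\p_yk}{g(x)g(y)}=\langle K_{w,s},K_{s,w}\rangle+\langle K_{w,v},K_{s,s}\rangle+\langle K_{s,s},K_{v,w}\rangle+\langle K_{s,v},K_{v,s}\rangle.
\end{align}
By (\ref{hyp}), $G_s\leq I$ and $G_v\leq\lambda I$. Moreover $\tr G_s=\nu$ and $\tr G_w=a^2$. The second formula in (\ref{K}) now gives
$$\iint|K_{w,s}|^2\leq a^2,\qquad\iint|K_{w,v}|^2\leq\lambda a^2,\qquad\iint|K_{s,s}|^2\leq\nu,\qquad\iint|K_{s,v}|^2\leq\lambda\nu,$$
and the same bounds with the two subscripts exchanged. As $|\chi|=1$, the Cauchy--Schwarz inequality bounds the right hand side of (\ref{cal}) by $a^2+2a\sqrt{\lambda\nu}+\lambda\nu$. With (\ref{mass}), this proves (\ref{mainineq}).
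\end{proof}

\begin{cor}\label{finite}
Inequality (\ref{local}) holds for the density of any finite family of holomorphic sections whose Gram matrix is at most the identity.
\end{cor}

\begin{proof}
By homogeneity we may assume $|\eta|\leq1$. Take $\lambda=0$ in Proposition \ref{main}. By (\ref{BK}),
\[a^2=\int_X|\db\eta|^2\tr\rho\,\omega+\int_X\eta^2\tr(\rho\Lambda)\,\omega.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Corollary \ref{finite} to the first $N$ elements of an orthonormal basis. Their densities increase to the Bergman density, which is locally bounded by the mean value inequality. The theorem follows by dominated convergence.
\end{proof}

\section{Bergman densities and the $L^2$ norm of the curvature}

In this section, we remove the cutoff function from (\ref{local}), first on the plane and then on compact surfaces. We repeatedly use that $\tr(\rho S)\leq\tr(\rho S_+)$ for Hermitian $S$, since $\rho\geq0$.

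\subsection{The plane}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume $\|\Lambda_+\|<\infty$. Let $\rho_N$ be the density of $N$ orthonormal holomorphic sections. Choose $0\leq\eta\leq1$ in $C_c^\infty(\C)$ with $\eta=1$ on $\{|z|\leq r\}$ and $|\db\eta|\leq1/r$. Corollary \ref{finite} gives
$$\|\eta\rho_N\|^2\leq\|\eta\rho_N\|\,\|\Lambda_+\|+N/r^2,$$
and hence $\|\eta\rho_N\|\leq\|\Lambda_+\|+\sqrt N/r$. Letting $r\to\infty$ and then $N\to\infty$, we obtain $\|\rho\|\leq\|\Lambda_+\|$ by Fatou's lemma.

For the optimality, take the trivial line bundle with $h=(1+|z|^2)^{-k}$, where $k\geq2$ is an integer. The $L^2$ holomorphic sections are the polynomials of degree at most $k-2$. The monomials are orthogonal, with $\|z^j\|^2=j!\,(k-2-j)!/(k-1)!$. Therefore
\begin{align}\label{example}
\Lambda=\frac{k}{(1+|z|^2)^2},\qquad\rho=\frac{k-1}{(1+|z|^2)^2},
\end{align}
and $\|\rho\|/\|\Lambda\|\to1$ as $k\to\infty$.
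\end{proof}

Periodic fields have infinite energy, but the inequality survives on each period cell.

\begin{cor}
Let $(E,h)$ be a line bundle over $\C$ whose mean curvature is periodic with respect to a lattice with cell $Q$. Then $\int_Q\rho^2\omega\leq\int_Q\rho\Lambda\,\omega$.
\end{cor}

\begin{proof}
Hermitian holomorphic line bundles over $\C$ with the same curvature are isomorphic, so $\rho$ is periodic. In (\ref{local}), take $0\leq\eta\leq1$ equal to $1$ on $\{|z|\leq r\}$, supported in $\{|z|\leq r+1\}$, and with $|\db\eta|\leq1$. The annulus contributes $O(r)$. Divide by $r^2$ and let $r\to\infty$.
\end{proof}

\subsection{Compact surfaces}

\begin{prop}\label{compact}
Let $(X,\omega)$ be compact. There is a constant $C$, depending only on $(X,\omega)$, such that every $(E,h)$ satisfies
$$\|\rho\|^2\leq\int_X\tr\big(\rho(\Lambda+C)\big)\,\omega.$$
\end{prop}

\begin{proof}
Choose finitely many coordinate discs $U_\alpha$ and real $\eta_\alpha\in C_c^\infty(U_\alpha)$ with $\sum_\alpha\eta_\alpha^2=1$. On $U_\alpha$ write $\omega=e^{\sigma}dm/\pi$, and consider the metric $e^\sigma h$ together with the flat form $dm/\pi$. For these data, an orthonormal basis of $H^0(X,E)$ restricts to a family with Gram matrix at most the identity. Its density is $e^\sigma\rho$, and the mean curvature is $e^\sigma\Lambda-\sigma_{z\bar z}$. Corollary \ref{finite}, with the cutoff $\xi_\alpha=e^{-\sigma/2}\eta_\alpha$, yields
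$$\int_X\eta_\alpha^2\tr\rho^2\,\omega\leq\int_X\eta_\alpha^2\tr(\rho\Lambda)\,\omega+\int_X\big(|\p_{\bar z}\xi_\alpha|^2-\xi_\alpha^2\sigma_{z\bar z}\big)\tr\rho\,\omega.$$
The bracket is a bounded function independent of $(E,h)$. Summing over $\alpha$ proves the proposition.
\end{proof}

On the sphere we keep track of the defect. Write $R=\Lambda+1$, which is the Riemann--Roch density.

\begin{prop}\label{sphere}
Every $(E,h)$ over $\PP^1$ satisfies $\int\tr\big(\rho(R-\rho)\big)\,\omega\geq0$. If equality holds, then $\rho$ is parallel.
\end{prop}

\begin{proof}
Let $u$ be an orthonormal basis of $H^0(\PP^1,E)$, of cardinality $N$, and take $\eta=1$ in the proof of Proposition \ref{main}. Then $s=u$, $v=0$ and $\iint k=N=\int\tr\rho\,\omega$. By (\ref{cal}) and (\ref{four}),
$$\|\rho\|^2-N=-\iint\chi\,\langle K_{w,u},K_{u,w}\rangle.$$
By (\ref{K}) and (\ref{BK}), both $\iint|K_{w,u}|^2$ and $\iint|K_{u,w}|^2$ are equal to $\int\tr(\rho\Lambda)\,\omega$. Consequently
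\begin{align}\label{square}
\int_{\PP^1}\tr\big(\rho(R-\rho)\big)\,\omega=\frac12\iint|K_{u,w}+\chi K_{w,u}|^2\geq0.
\end{align}

If this vanishes, then $K_{u,w}=-\chi K_{w,u}$ off the diagonal of $\C\times\C$. The two kernels are continuous, while $\chi(x,y)$ takes every value of modulus one for $y$ arbitrarily close to $x$. Hence $K_{w,u}(x,x)=0$. Since $\bar Du_j=0$, this says that $D\rho=0$. As $\rho$ is Hermitian, it is parallel.
\end{proof}

We will use one more elementary fact.

\begin{lemma}\label{split}
If $\Lambda$ is parallel on $\PP^1$, then $(E,h)$ is a holomorphic orthogonal direct sum of line bundles $\mathcal O(k)$ with their Fubini--Study metrics.
\end{lemma}

\begin{proof}
The eigenbundles of $\Lambda$ are parallel, so we may assume that $\Lambda$ is a constant scalar. Then $\operatorname{End}E$ is flat, and it has trivial holonomy because $\PP^1$ is simply connected. Thus an orthogonal decomposition of one fibre into lines extends to a parallel decomposition of $E$. Each summand has constant curvature, so its metric is a constant multiple of the Fubini--Study metric.
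\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The first assertion follows from Proposition \ref{compact} and the Cauchy--Schwarz inequality. On $\PP^1$ we have
$$\|R_+\|^2-\|\rho\|^2\geq\|R_+-\rho\|^2+2\int_{\PP^1}\tr\big(\rho(R-\rho)\big)\,\omega,$$
so Proposition \ref{sphere} gives $\|\rho\|\leq\|R_+\|$.

If equality holds, then $\rho=R_+$ and $\rho$ is parallel. Its kernel and its image form a parallel orthogonal decomposition of $E$. On the kernel, $R\leq0$. On the image, $R=\rho$ is parallel and positive, so Lemma \ref{split} splits the image into bundles $\mathcal O(k)$ with $k+1>0$.

Conversely, a bundle with $\Lambda\leq-1$ has no nonzero holomorphic section by (\ref{BK}), so $\rho=R_+=0$ on it. On $\mathcal O(k)$ with $k\geq0$, rotation invariance gives $\rho=k+1=R$.
\end{proof}

\section{Two applications: the Pauli operator and the determinant}

In this section, we extend the planar inequality to sections which are not holomorphic, and deduce Theorem \ref{D}. We then return to the sphere and prove Theorem \ref{E}.

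\subsection{The Pauli operator}
The next proposition is a Lieb--Thirring inequality in which the $(1,0)$-derivative carries the semiclassical constant, up to $\ve$. As in Rumin's proof of the classical inequality \cite{Rum}, we cut off the energy at a level determined by the density.

\begin{prop}\label{aniso}
For every $\ve>0$ there is a constant $C'_\ve$ with the following property. Let $(E,h)$ be a line bundle over $\C$, and let $u_1,\dots,u_N$ be orthonormal smooth sections with compact support. Put
$$\rho=\sum_i|u_i|^2,\qquad\tau=\sum_i\|\nabla'u_i\|^2,\qquad T=\sum_i\|\db u_i\|^2.$$
Then $\|\rho\|^2\leq(1+\ve)\tau+C'_\ve T$.
\end{prop}

\begin{proof}
A unitary change of the family does not affect $\rho$, $\tau$ or $T$. So we may assume that the $\db u_i$ are mutually orthogonal. Set $\lambda_i=\|\db u_i\|^2$.

Fix $\theta\in C_c^\infty((-1,1))$ with $0\leq\theta\leq1$ and $\sum_{j\in\mathbb Z}\theta(s-j)^2=1$, and let $c_0=\sup_s\sum_j\theta'(s-j)^2$. For $0<\delta<1/4$ and $j\in\mathbb Z$, put
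$$\Gamma=e^{1/\delta},\qquad\ell_j=\delta^2\Gamma^{j-1},\qquad\eta_j=\theta(\delta\log\rho-j),$$
with $\eta_j=0$ where $\rho=0$. Then $\eta_j\in C_c^\infty(\C)$, and $\sum_j\eta_j^2=1$ on $\{\rho>0\}$. On $Z_j=\supp\eta_j$ we have $\Gamma^{j-1}<\rho<\Gamma^{j+1}$. In particular, each point lies in at most two of the sets $Z_j$.

Let $\rho_j$ be the density of the subfamily $\{u_i:\lambda_i\leq\ell_j\}$. This subfamily satisfies (\ref{hyp}) with $\lambda=\ell_j$. Since $\ell_j\leq\delta^2\rho$ on $Z_j$, Proposition \ref{main} gives
\begin{align}\label{low}
\int\eta_j^2\rho_j^2\,\omega\leq(a_j+b_j)^2\leq(1+\delta)a_j^2+(1+\delta^{-1})b_j^2,
\end{align}
where
$$a_j^2=\sum_{i=1}^N\|\nabla'(\eta_ju_i)\|^2,\qquad b_j^2=\delta^2\int_{Z_j}\rho^2\omega.$$
Clearly
\begin{align}\label{bj}
(1+\delta^{-1})\sum_jb_j^2\leq2\delta(1+\delta)\|\rho\|^2\leq4\delta\|\rho\|^2.
\end{align}
When we expand $\sum_ja_j^2$, the mixed terms cancel, because $\sum_j\eta_j\p_z\eta_j=0$ on $\{\rho>0\}$. Also
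$$\sum_j|\p_z\eta_j|^2\leq c_0\delta^2\frac{|\p_z\rho|^2}{\rho^2},\qquad|\p_z\rho|^2\leq2\rho\sum_i\big(|Du_i|^2+|\bar Du_i|^2\big).$$
Therefore
\begin{align}\label{aj}
\sum_ja_j^2\leq\tau+2c_0\delta^2(\tau+T).
\end{align}

We now account for the sections that were left out. Using $\rho^2-\rho_j^2\leq2\rho(\rho-\rho_j)$ and $\int(\rho-\rho_j)\,\omega=\#\{i:\lambda_i>\ell_j\}$, we get
\begin{align}\label{high}
\sum_j\int\eta_j^2(\rho^2-\rho_j^2)\,\omega\leq2\sum_i\sum_{j:\,\ell_j<\lambda_i}\Gamma^{j+1}\leq\frac{4\Gamma^2}{\delta^2}\sum_i\lambda_i=\frac{4\Gamma^2}{\delta^2}T.
\end{align}
Here we summed a geometric series, using $\Gamma\geq2$. Combining (\ref{low})--(\ref{high}), we arrive at
$$(1-4\delta)\|\rho\|^2\leq(1+\delta)(1+2c_0\delta^2)\,\tau+\Big(2c_0\delta^2(1+\delta)+\frac{4\Gamma^2}{\delta^2}\Big)T.$$
It suffices to take $\delta$ small in terms of $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
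The unitary connection $\nabla-\sqrt{-1}A$ is the Chern connection of a holomorphic structure on the trivial Hermitian line bundle. For it, $\Lambda=B/2$ and $H_+=-4D\bar D$. Complex conjugation transforms $H_-$ into the operator $H_+$ associated with $-A$.

Take two finite families $\{\psi_i^+\}$ and $\{\psi_i^-\}$ in $C_c^\infty(\R^2)$, each orthonormal in $L^2(dm)$, and put
$$n_\pm=\sum_i|\psi_i^\pm|^2,\qquad\mathcal T_\pm=\sum_i(H_\pm\psi_i^\pm,\psi_i^\pm),\qquad n=n_++n_-,\qquad\mathcal T=\mathcal T_++\mathcal T_-.$$
For the sections $u_i=\sqrt\pi\,\psi_i^+$ we have $\rho=\pi n_+$ and $T=\mathcal T_+/4$. Moreover $\tau=T+\frac12\int n_+B\,dm$ by (\ref{BK}). Applying Proposition \ref{aniso} to these sections and to the conjugates of the other family, we find a constant $C''_\ve$ with
$$\|n_\pm\|_2^2\leq\pm\frac{1+\ve}{2\pi}\int n_\pm B\,dm+C''_\ve\,\mathcal T_\pm.$$
Add the two inequalities, and set $\beta=\frac{1+\ve}{2\pi}\|B\|_2$ and $d=\|n_+-n_-\|_2$. We obtain $\frac12(\|n\|_2^2+d^2)\leq\beta d+C''_\ve\mathcal T$. Since $2\beta d-d^2\leq\beta^2$, it follows that
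\begin{align}\label{density}
\|n\|_2^2\leq\beta^2+2C''_\ve\,\mathcal T.
\end{align}

For a single function, (\ref{density}) shows that $V$ is form bounded with respect to $H_\pm$ with relative bound zero. So $P_A-V$ is defined as a form sum, with form core $C_c^\infty$. For general families, (\ref{density}) gives
$$\int Vn\,dm-\mathcal T\leq\beta\|V\|_2+\|V\|_2\sqrt{2C''_\ve\mathcal T}-\mathcal T\leq\beta\|V\|_2+\frac{C''_\ve}{2}\|V\|_2^2.$$
By the min--max principle for $H_+-V$ and $H_--V$, the negative spectrum is discrete, and $\sum_j|e_j|$ is the supremum of the left hand side. This proves (\ref{pauli}).

For the optimality, take $V=(1+|z|^2)^{-2}$ and $B=2kV$, the field of example (\ref{example}). The $L^2$ holomorphic sections lie in the form domain of $H_+$ and have zero energy, as one sees by cutting them off. With these sections as trial states,
$$\sum_j|e_j|\geq\frac{k-1}{\pi}\|V\|_2^2=\frac{k-1}{k}\cdot\frac{1}{2\pi}\|B\|_2\|V\|_2.$$
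As $k\to\infty$, the term $C\|V\|_2^2$ stays fixed for any constant $C$. So the coefficient cannot be smaller than $1/2\pi$.
\end{proof}

\subsection{The determinant along the Yang--Mills flow}
Let $(E,h)$ be a bundle over $\PP^1$, and let $\rho_1\in\operatorname{End}E$ be the density of an orthonormal basis of harmonic $E$-valued $(0,1)$-forms. We recall the anomaly formula (cf. \cite{Qui}, \cite{BGS}): for any smooth family of metrics $h_t$ on $E$,
\begin{align}\label{anomaly}
\frac{d}{dt}\log{\det}'\Delta_{h_t}=\int_{\PP^1}\tr\big(h^{-1}\dot h\,(\rho-\rho_1-R)\big)\,\omega.
\end{align}
The flow in Theorem \ref{E} has a smooth solution for all $t\geq0$ and is gauge equivalent to the Yang--Mills flow \cite{Don}.

\begin{proof}[Proof of Theorem \ref{E}]
Give $E^*\otimes K_{\PP^1}$ the metric induced by $h$ and $\omega$. By Serre duality, its Bergman density is the transpose of $\rho_1$. Its mean curvature is $-\Lambda^{\top}-2$, so its Riemann--Roch density is $-R^{\top}$. Proposition \ref{sphere}, applied to both bundles, gives
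\begin{align}\label{two}
\int\tr\big(\rho(R_+-\rho)\big)\,\omega\geq0,\qquad\int\tr\big(\rho_1(R_--\rho_1)\big)\,\omega\geq0.
\end{align}
By the Riemann--Roch theorem, $\int\tr(\rho-\rho_1-R)\,\omega=0$. So we may replace $h^{-1}\dot h=-(\Lambda-\mu)$ by $-R$ in (\ref{anomaly}). Using (\ref{two}) in the last step, we get
\begin{align*}
\frac{d}{dt}\log{\det}'\Delta_{h_t}&=\int\tr\big(R(R-\rho+\rho_1)\big)\,\omega\\
&\geq\int\tr\big(R_+(R_+-\rho)\big)\,\omega+\int\tr\big(R_-(R_--\rho_1)\big)\,\omega\\
&\geq\|R_+-\rho\|^2+\|R_--\rho_1\|^2.
\end{align*}

If the derivative vanishes, then $\rho=R_+$ and $\rho_1=R_-$. Equality then holds in Proposition \ref{sphere} for both bundles, so $R=\rho-\rho_1$ is parallel, and Lemma \ref{split} applies. Conversely, a direct sum of line bundles with Fubini--Study metrics has $\rho-\rho_1=R$, and (\ref{anomaly}) vanishes.
\end{proof}

For a line bundle, the flow is the linear heat equation for the weight of $h$, and it converges smoothly to a Fubini--Study metric. In this case Theorem \ref{E} gives another proof of the extremal property established in \cite{B2}.

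\end{document}
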